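\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\noindent{\bf Proof:\ }}{\hfill$\Box$\medskip}
\newcommand{\npf}{\hfill$\Box$\medskip}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Counting and finding heaviest $H$-subgraphs\\ below the matrix multiplication bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The standard way to find or count copies of a fixed $h$-vertex graph $H$ in an $n$-vertex graph is to divide the vertices of $H$ into three groups and compute one matrix product. With the current exponents of matrix multiplication, recently announced to be optimal, this takes about $n^{3.125}$ time for $h=4$, $n^4$ time for $h=5$, and $n^{3h/4}$ time for large $h$.

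We give polynomially faster deterministic algorithms for every $h\ge4$ other than $h=6$. In particular, $5$-cliques can be counted in $O(n^{3.97})$ time, which the standard method could not achieve even with quadratic-time matrix multiplication. We count $4$-cliques in $O(n^{3.1245})$ time, and $h$-cliques in $O(n^{0.7478h})$ time for large $h$. The same bounds hold for induced copies of any $H$, and for finding a heaviest copy under polynomially bounded integer vertex weights. For $h=4$, and with randomization for large $h$, the weights may be arbitrary reals.
\end{abstract}

\section{Introduction}

Itai and Rodeh \cite{IR78} observed that one matrix product detects a triangle. Ne\v{s}et\v{r}il and Poljak \cite{NP85} extended this to any fixed pattern $H$, by viewing a copy of $H$ as a triangle on three tuples of vertices. Eisenbrand and Grandoni \cite{EG04} refined the method using rectangular products. The resulting running time became the benchmark for weighted problems as well. Vassilevska, Williams and Yuster \cite{VWY06} gave the first polynomial improvements over exhaustive search for finding a heaviest $H$-subgraph of a real vertex-weighted graph, and for a few pattern sizes they essentially matched the unweighted bound. Czumaj and Lingas \cite{CL09} later matched it for triangles. The $k$-Clique Hypothesis of fine-grained complexity asserts that, for cliques, the benchmark cannot be improved by a polynomial factor.

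In this paper we improve the benchmark for all pattern sizes $h\ge4$ but one. To state it we need the following function.

\begin{definition}
For reals $a\ge b\ge c>0$ let
$$
\varphi(a,b,c)=\begin{cases} a+b & \text{if } c(a+b)\le ab,\\[2pt]
a+b+\dfrac{(c(a+b)-ab)^2}{4abc} & \text{otherwise,}\end{cases}
$$
and extend $\varphi$ to a symmetric function. Put
$\beta(h)=\varphi(\lceil h/3\rceil,\lceil (h-1)/3\rceil,\lfloor h/3\rfloor)$.
\end{definition}

Let $\omega(a,b,c)$ be the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix, and let $\omega=\omega(1,1,1)$. Following the proof that $\omega\le9/4$ \cite{Op26a}, it was shown that $\omega(a,b,c)\le\varphi(a,b,c)$ \cite{Uz26,ABZ26}. The algorithm of \cite{EG04} therefore runs in $n^{\beta(h)+o(1)}$ time. Here $\beta(4)=3.125$, $\beta(5)=4$, and $\beta(h)=3h/4$ when $3$ divides $h$. Matching lower bounds on these matrix multiplication exponents have been announced \cite{Op26b,Va26}. Our proofs use only the upper bounds.

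Our first result concerns the two smallest cases.

\begin{theorem}\label{t-small}
Let $H$ be a graph with $h$ vertices and let $G$ be a graph with $n$ vertices. The induced $H$-subgraphs of $G$ can be counted deterministically in $O(n^{3.1245})$ time if $h=4$, and in $O(n^{3.97})$ time if $h=5$.
\end{theorem}

For $h=5$ the standard method builds a matrix with $n^4$ entries. Thus Theorem \ref{t-small} beats it whatever the exponents of matrix multiplication are. It also goes below the $\Omega(n^{\lceil 2h/3\rceil})$ lower bound that Austrin, Kaski and Kubjas \cite{AKK19} proved for counting cliques in their tensor network model.

A different algorithm covers all patterns with at least seven vertices.

\begin{theorem}\label{t-all}
For every $h\ge7$ there is an $\varepsilon_h>0$ such that, for every graph $H$ with $h$ vertices, the induced $H$-subgraphs of an $n$-vertex graph can be counted deterministically in $O(n^{\beta(h)-\varepsilon_h})$ time.
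\end{theorem}

For large patterns, the saving in the exponent is linear in $h$.

\begin{theorem}\label{t-large}
For every fixed graph $H$ with $h$ vertices, the induced $H$-subgraphs of an $n$-vertex graph can be counted deterministically in $O(n^{0.74777h+57})$ time. This is $O(n^{0.7478h})$ for all sufficiently large $h$.
\end{theorem}

We then return to the MAX $H$-SUBGRAPH problem of \cite{VWY06}. As in that paper, real numbers may only be added and compared.

\begin{theorem}\label{t-weight}
Let $H$ be a fixed graph with $h$ vertices and let $G$ be a vertex-weighted graph with $n$ vertices. An induced $H$-subgraph of maximum weight, if one exists, can be found
\begin{itemize}
\item[(i)] deterministically within the bounds of Theorems \ref{t-small}, \ref{t-all} and \ref{t-large}, if the weights are integers of absolute value $n^{O(1)}$;
\item[(ii)] deterministically in $O(n^{3.1245})$ time, if $h=4$ and the weights are real;
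\item[(iii)] with high probability in $O(n^{0.74777h+C})$ time, where $C$ is an absolute constant, if the weights are real.
\end{itemize}
\end{theorem}

All of the counting algorithms rest on one identity. Consider two vertices $x,y$ of the pattern. The sum over their images is an inner product $P^TQ$, where $P$ collects some of the edges at $x$ and $y$, and $Q$ collects the others. We write the identity matrix as $L+S$. The matrix $L$ has low rank, so $P^TLQ$ is cheaper than usual under the usual grouping of the vertices. The matrix $S$ forces the value of $x$ in $P$ to be correlated with the value of $y$ in $Q$. Few pairs are correlated, so $P^TSQ$ is cheaper than usual under a {\em different} grouping.

This idea has close predecessors. Hrube\v{s} \cite{Hr24} showed that combining two groupings of the arguments of a multilinear form can be polynomially cheaper than using either one. Decompositions of the identity into a low-rank part and a part that exchanges indices drive the refutation of the Hyperclique Hypothesis by Alman, Li, Pant, Pratt and Williams \cite{ALPPW26} (see also \cite{CIMY26,Fi26}). They point out that their decomposition is also an ingredient of the announced refutation of the Exponential Time Hypothesis \cite{Op26c}. Our particular decomposition is a linear-algebraic relative of the nearly complete Ruzsa--Szemer\'edi graphs of Alon, Moitra and Sudakov \cite{AMS12}, and of their use in coded caching \cite{STD17}. It replaces their error-correcting code by a low-degree polynomial, in the style of Frankl and Wilson \cite{FW81}.

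For cliques in graphs, Jabal Ameli, Mohrin and Nederlof \cite{JMN26} recently counted $6$-cliques in $O(n^{5.97})$ time and logarithmic space. They cite a manuscript entitled {\em The $k$-Clique hypothesis is dead, for good}, which we know only through that citation. We therefore claim no priority for refuting the $k$-Clique Hypothesis as such, and we cannot rule out an overlap between that manuscript and the bounds above.

Section 2 constructs $L$ and $S$. Theorem \ref{t-small} is proved in Section 3, Theorems \ref{t-all} and \ref{t-large} in Section 4, and Theorem \ref{t-weight} in Section 5. Section 6 lists open problems, including the case $h=6$, which we do not resolve.

\section{Splitting the identity matrix}

Logarithms are to base $2$, $\ent(\cdot)$ is the binary entropy function, and $[\,\cdot\,]$ is the indicator of a condition. A computation {\em has exponent $e$} if it takes $O(n^{e+\varepsilon})$ operations for every fixed $\varepsilon>0$.

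\subsection{Clique sums and matrix products}

Suppose we have $h$ variables, each ranging over $n$ values, and a table $g_{uv}$ of rational numbers for each unordered pair of variables $u,v$. The associated {\em clique sum} is
$$
\Gamma=\sum_{\text{assignments}}\ \prod_{\{u,v\}} g_{uv}(u,v).
$$
We use the same letter for a variable and its value, and usually omit the arguments. A primed subscript means the same table at the primed value. For example, $g_{x'z}$ stands for $g_{xz}(x',z)$.

Take one variable for each vertex of $H$. Let $g_{uv}$ be the adjacency matrix of $G$ if $uv$ is an edge of $H$, and that of the complement of $G$ otherwise. Both have zero diagonal, so $\Gamma$ is the number of induced $H$-subgraphs times the number of automorphisms of $H$. It therefore suffices to evaluate clique sums. By padding the tables with zeros we may assume that $\log n$ is an integer divisible by $30$.

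The only deep result needed for counting is the following.

\begin{theorem}[{\cite[Theorem 1.2]{ABZ26}}, following \cite{Op26a,Uz26}]\label{t-mm}
Over every field, $\omega(a,b,c)\le\varphi(a,b,c)$.
\end{theorem}

In particular, computing $\tr(ABC)$, where the three index sets have sizes $n^a,n^b,n^c$, has exponent $\varphi(a,b,c)$. Note that $\varphi(a,b,c)$ is at least the sum of any two of its arguments. We call the product of an $n^a\times n^c$ matrix and an $n^c\times n^b$ matrix {\em thin} if $c(a+b)\le ab$. This holds whenever $c\le\min\{a,b\}/2$. A thin product has exponent $a+b$, the exponent of the size of its output.

We count arithmetic operations over the rationals. The only divisions are by a finite set of constants, which come from fixed bilinear algorithms and from interpolation on at most five points. To count subgraphs on a word RAM, we run the algorithm modulo $O(\log n)$ small primes that do not divide these constants, and apply the Chinese Remainder Theorem.

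\subsection{The splitting lemma}

Fix $q\in\{2,4\}$ and a rational $0<\Delta<1/2$. Let $I=\{0,1\}^r$ and $J=\{0,\ldots,q-1\}^r$. For $x\in I$ and $y\in J$ define
$$
\sigma(x,y)=\sum_{i=1}^r(2x_i-1)\Bigl(y_i-\frac{q-1}{2}\Bigr).
$$
We call the pair $(x,y)$ {\em biased} if $|\sigma(x,y)|>\Delta r$. The fraction of pairs that are biased is at most
\begin{equation}\label{e-biased}
2\cdot2^{-(1-\ent(1/2-\Delta))r}\quad\text{if } q=2,
\qquad\qquad
2e^{-2\Delta^2r/5}\quad\text{if } q=4.
\end{equation}
Indeed, for $q=2$, $\sigma(x,y)$ is $r/2$ minus the Hamming distance, and we use the standard bound on the volume of a Hamming ball. For $q=4$, the summands of $\sigma$ are independent and uniform on $\{\pm\frac12,\pm\frac32\}$. Their moment generating function is $\cosh(t)\cosh(t/2)\le e^{5t^2/8}$, and Chernoff's bound applies.

\begin{lemma}\label{l-split}
There are matrices $L$ and $S$, with rows and columns indexed by $I\times J$, such that $L+S=\Id$ and the following hold.
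\begin{itemize}
\item[(a)] If $S[(x,y),(x',y')]\ne0$, then $(x,y')$ is biased and $x'-x=\pm(y'-y)$.
\item[(b)] A row vector can be multiplied by $L$, and hence by $S$, in $r^{O(1)}|I||J|$ operations.
\item[(c)] There are functions $\lambda_t,\mu_t,\nu_t$ with
$$
L[(x,y),(x',y')]=\sum_{t=1}^R\lambda_t(x,y)\,\mu_t(x')\,\nu_t(y'),
$$
where $R=O(r2^{\kappa r})$ and
$\kappa=\ent(\frac\Delta2)+\frac\Delta2\log(q-1)+(1-\frac\Delta2)\log(q+1)$.
\item[(d)] If $q=2$, then $L=UV$, where $U$ has $O(r2^{(3+\ent(\Delta))r/2})$ columns. For vectors $P$ and $Q$, both $P^TU$ and $VQ$ can be computed in $r^{O(1)}4^r$ operations.
\end{itemize}
Each entry of these matrices and functions can be computed in $r^{O(1)}$ time.
\end{lemma}

\begin{proof}
Identify $x\in I$ with the set of its nonzero coordinates. For $s\in\{0,\ldots,q\}^r$ let $K(s)=\{i: 0<s_i<q\}$. If $x+y=s$, then $x_i=0$ where $s_i=0$ and $x_i=1$ where $s_i=q$, while $x$ is arbitrary on $K(s)$. So the pairs with sum $s$ correspond to the subsets of $K(s)$. For $0\le m\le r$ and $T\subseteq K(s)$, define the row vector
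$$
f_{s,m,T}(x',y')=[\,x'+y'=s,\ |x'|=m,\ T\cap x'=\emptyset\,].
$$

Suppose that $\sigma(x,y)\ge0$. Put $s=x+y$, $m=|x|$ and $d=\lfloor(\Delta r-\sigma(x,y))/2\rfloor$. Row $(x,y)$ of $L$ is defined to be
\begin{equation}\label{e-row}
\sum_{T\subseteq x\cap K(s),\ |T|\le d}(-1)^{|T|}f_{s,m,T}.
\end{equation}
If $\sigma(x,y)<0$, let $\bar y_i=q-1-y_i$, so that $\sigma(x,\bar y)=-\sigma(x,y)$, and put $L[(x,y),(x',y')]=L[(x,\bar y),(x',\bar y')]$. Finally let $S=\Id-L$. We verify the claims for the rows with $\sigma\ge0$. The other rows are treated in the same way after reflecting $y$ and $y'$. This changes the sign in (a) and at most doubles the counts in (b), (c) and (d).

(a) If $d<0$, then the row of $L$ is zero and $(x,y)$ is itself biased, as required. Let $d\ge0$. The entry of (\ref{e-row}) at $(x',y')$ vanishes unless $x'+y'=x+y$ and $|x'|=|x|$. In that case put $j=|x\setminus x'|=|x'\setminus x|$. Since $x\setminus x'\subseteq K(s)$, the entry is
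$$
\sum_{i=0}^{d}(-1)^i\binom ji .
$$
If $j=0$, then $(x',y')=(x,y)$ and the entry is $1$. If $1\le j\le d$, the entry is $0$. So a nonzero entry of $S$ has $j\ge d+1$. As $y'-y=x-x'$, we get
$$
\sigma(x,y')=\sigma(x,y)+\sum_i(2x_i-1)(x_i-x'_i)=\sigma(x,y)+2j>\Delta r.
$$

(b) Let $P^T$ be the row vector. Treat separately the rows $(x,y)$ with each given value of $(s,m,d)$. For every $T\subseteq K(s)$, let $F(T)$ be the sum of $P(x,y)$ over those rows with $x\supseteq T$. The contribution of these rows to a column $(x',y')$ with $x'+y'=s$ and $|x'|=m$ is the sum of $(-1)^{|T|}F(T)$ over all $T\subseteq K(s)\setminus x'$ with $|T|\le d$. All sums over supersets, or over subsets, can be computed in $O(r2^{|K(s)|})$ operations by processing one coordinate at a time (Yates's algorithm). Since $\sum_s2^{|K(s)|}=|I||J|$, the claim follows.

(c) Only sets with $|T|\le\Delta r/2$ occur in (\ref{e-row}). Fix $m$, such a set $T$, and the restriction $s_T\in\{1,\ldots,q-1\}^T$. For every choice of numbers $z_i\in\{0,\ldots,q\}$, $i\notin T$, define (with $0^0=1$)
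$$
\mu(x')=[\,|x'|=m,\ T\cap x'=\emptyset\,]\prod_{i\notin T}z_i^{x'_i},
\qquad
\nu(y')=[\,y'_T=s_T\,]\prod_{i\notin T}z_i^{y'_i}.
$$
Then
$$
\mu(x')\nu(y')=\sum_s\Bigl(\prod_{i\notin T}z_i^{s_i}\Bigr)f_{s,m,T}(x',y'),
$$
where $s$ ranges over the extensions of $s_T$. The matrix of this linear system is a Kronecker power of an invertible Vandermonde matrix of order $q+1$. Hence each $f_{s,m,T}$ is a linear combination of the products $\mu\nu$, and each coefficient is a product of at most $r$ constants. Substituting in (\ref{e-row}) gives the functions $\lambda_t$. The number of products is at most
$$
(r+1)\sum_{i\le\Delta r/2}\binom ri(q-1)^i(q+1)^{r-i}\le(r+1)2^{\kappa r}.
$$
The inequality is Chernoff's bound for the binomial distribution with success probability $(q-1)/(2q)$, which exceeds $\Delta/2$.

(d) For $q=2$ we have $\sigma(x,y)=r/2-|K(s)|$, so $\sigma$ and $d$ depend only on $s$. Index the columns of $U$ and the rows of $V$ by the triples $(s,m,T)$ with $\sigma\ge0$, $T\subseteq K(s)$ and $|T|\le d$. Let the corresponding row of $V$ be $f_{s,m,T}$, and put
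$$
U[(x,y),(s,m,T)]=(-1)^{|T|}[\,x+y=s,\ |x|=m,\ T\subseteq x\,].
$$
Then $UV$ has the rows (\ref{e-row}), and both factors are applied by Yates's algorithm as in (b).

It remains to count the pairs $(s,T)$. Encode such a pair as a word of length $r$, with the letter $-$ on $T$, the letter $+$ on $K(s)\setminus T$, and the letter $s_i\in\{0,2\}$ elsewhere. Let $r_-$ and $r_+$ be the numbers of letters $-$ and $+$. The conditions $\sigma\ge0$ and $|T|\le d$ give
$$
r_++r_-\le r/2,\qquad r_+-r_-\ge(1/2-\Delta)r .
$$
Draw letters independently, with probabilities $\frac14,\frac14,\frac{1-\Delta}2,\frac\Delta2$ for $0,2,+,-$. Put $A=\log(2-2\Delta)$ and $B=\log(2\Delta)$, so that $A+B<0<A-B$. The logarithm of the probability of our word is
\begin{align*}
-2r+(r_++r_-)\frac{A+B}2+(r_+-r_-)\frac{A-B}2
&\ge-2r+\frac r2\bigl((1-\Delta)A+\Delta B\bigr)\\
&=-\frac{3+\ent(\Delta)}2\,r .
\end{align*}
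So there are at most $2^{(3+\ent(\Delta))r/2}$ such words.
\end{proof}

\section{Subgraphs with four and five vertices}

\noindent{\bf Proof of Theorem \ref{t-small}:}\,
Call the variables $x,y,u,v,z$. If $h=4$, then $v$ is a dummy variable with a single value and its tables are all ones. In both cases $v$ has $n^{h-4}$ values. We apply Lemma \ref{l-split} with $|I|=n^\gamma$, $|J|=n^{\gamma'}$ and the following parameters.
$$
\begin{array}{c|ccccccc}
h&q&\Delta&\gamma&\gamma'&p&\kappa&\rho\\ \hline
4&4&0.046&1/30&1/15&15&<2.4630&0.00061\\
5&2&0.126&1/3&1/3&2&<1.8244&0.03080
\end{array}
$$
Among the binary digits of $x$ mark $p$ disjoint blocks, each encoding an element of $I$. Among those of $y$ mark $p$ disjoint blocks, each encoding an element of $J$. This is possible because $p\gamma\le p\gamma'\le1$. Let $\Omega$ be the set of pairs of values $(x,y)$ whose $j$th blocks form a biased pair for every $j$. By (\ref{e-biased}),
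$$
|\Omega|=O(n^{2-\rho}).
$$
Indeed, for $h=4$ we have $\Delta^2/(5\ln2)>0.00061$, and for $h=5$ we have $\frac23(1-\ent(0.374))>0.0308$.

For fixed $u,v,z$ define two vectors of length $n^2$ by
$$
P(x,y)=g_{xy}\,g_{xu}\,g_{yv},\qquad Q(x,y)=(g_{xv}\,g_{xz})(g_{yu}\,g_{yz}).
$$
Then
\begin{equation}\label{e-five}
\Gamma=\sum_{u,v,z}g_{uv}\,g_{uz}\,g_{vz}\;P^TQ .
\end{equation}
Let $L_j$ and $S_j$ be the $n^2\times n^2$ matrices that act as $L$ and $S$ on the $j$th blocks of $x$ and $y$, and as the identity on all other digits. Matrices with different indices commute, and
\begin{equation}\label{e-tel}
\Id=\sum_{j=1}^pS_1\cdots S_{j-1}L_j\;+\;S_1\cdots S_p .
\end{equation}
We insert (\ref{e-tel}) between $P^T$ and $Q$ in (\ref{e-five}), and evaluate the $p+1$ terms separately.

\medskip
{\em The term containing $L_j$.}
Write $x=(x_0,\xi)$ and $y=(y_0,\eta)$, where $\xi$ and $\eta$ are the $j$th blocks. For each index $t$ in Lemma \ref{l-split}(c) define
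\begin{align*}
A_t[(x_0,v),(y_0,u)]&=g_{uv}\sum_{\xi}g_{xu}\sum_{\eta}\lambda_t(\xi,\eta)\,g_{xy}\,g_{yv},\\
B_t[(y_0,u),z]&=g_{uz}\sum_\eta\nu_t(\eta)\,g_{yu}\,g_{yz},\\
C_t[z,(x_0,v)]&=g_{vz}\sum_\xi\mu_t(\xi)\,g_{xv}\,g_{xz}.
\end{align*}
For each $(u,v)$, view the corresponding entries of $A_t$ as a row vector indexed by $(x_0,y_0)$, and apply $S$ to it on each of the first $j-1$ pairs of blocks. Call the resulting matrix $A'_t$. By Lemma \ref{l-split}(c), the term equals $\sum_t\tr(A'_tB_tC_t)$.

Fix $t$. The three index sets have sizes $n^{h-3-\gamma}$, $n^{2-\gamma'}$ and $n$. We check that building the matrices has exponent at most $h-1-\gamma-\gamma'$, the exponent of the size of $A_t$.
\begin{itemize}
\item The matrix $C_t$, and the inner sums in $A_t$ for all $(x,y_0,v)$, are computed directly. This has exponent $h-2$, which is small enough because $\gamma+\gamma'\le1$.
\item For each $x_0$, the outer sum in $A_t$ is a product with rows $(y_0,v)$, inner index $\xi$ and columns $u$. This product is thin.
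\item The passage from $A_t$ to $A'_t$ takes nearly linear time, by Lemma \ref{l-split}(b).
\item For each $y_0$, the sum in $B_t$ is a thin product with rows $u$, inner index $\eta$ and columns $z$. In total this has exponent $3-\gamma'$.
\end{itemize}
The last item is within the stated bound when $h=5$. When $h=4$ it exceeds that bound, but it is the exponent of the size of $B_t$. In all cases, therefore, the construction is no more expensive than the trace. Summing over $t$, the term has exponent
$$
\gamma\kappa+\varphi(h-3-\gamma,\,2-\gamma',\,1)<
\begin{cases}0.08210+3.04223<3.1244&\text{if } h=4,\\ 0.60814+3.36112<3.9693&\text{if } h=5.\end{cases}
$$

\medskip
{\em The term $S^*=S_1\cdots S_p$.}
If $S^*[(x,y),(x',y')]\ne0$, then $(x,y')\in\Omega$ by Lemma \ref{l-split}(a), and $x'$ agrees with $x$ outside the blocks. Moreover, given $x,x',y'$, there are at most $2^p$ possible values of $y$, one for each choice of signs in Lemma \ref{l-split}(a). For $(x,y')\in\Omega$ define
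\begin{align*}
M[(x,y',v),x']&=g_{x'v}\sum_yS^*[(x,y),(x',y')]\,g_{xy}\,g_{yv},\\
D[(x,y'),(v,z)]&=g_{y'z}\sum_{x'}M[(x,y',v),x']\,g_{x'z}.
\end{align*}
The term equals
\begin{equation}\label{e-regroup}
\sum_{(x,y')\in\Omega}\ \sum_{(v,z)}\ \sum_u\ D[(x,y'),(v,z)]\cdot(g_{vz}\,g_{uv}\,g_{uz})\cdot(g_{xu}\,g_{y'u}).
\end{equation}
This is again the trace of a product of three matrices, but the groups are now $(x,y')$, $(v,z)$ and $u$.

Only $n^{p\gamma}\le n$ values of $x'$ matter for each row of $M$, so computing $M$ has exponent at most $h-1-\rho$. To compute $D$, fix the digits of $x$ outside the blocks, in one of $n^{1-p\gamma}$ ways. What remains is the product of an $O(n^{h-3+p\gamma-\rho})\times n^{p\gamma}$ matrix and an $n^{p\gamma}\times n$ matrix. The exponents of its dimensions are $(\frac32-\rho,\frac12,1)$ for $h=4$ and $(\frac83-\rho,\frac23,1)$ for $h=5$. Both products are thin, so computing $D$ has exponent $h-1-\rho$ as well. The trace (\ref{e-regroup}) dominates, and its exponent is
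$$
\varphi(2-\rho,\,h-3,\,1)=
\begin{cases}3-\rho+\frac1{4(2-\rho)}<3.12443&\text{if } h=4,\\[3pt]
4-\rho+\frac{\rho^2}{8(2-\rho)}<3.9693&\text{if } h=5.\end{cases}
$$
This proves the theorem. \npf

\section{Larger subgraphs}

In this section $q=2$. Let $E$ be the set of $e\in\{0,1\}^r$ whose weight differs from $r/2$ by more than $\Delta r$. Then $|E|\le2\cdot2^{\ent(1/2-\Delta)r}$, and $(x,y')$ is biased if and only if $x\oplus y'\in E$. By Lemma \ref{l-split}(a), every nonzero entry $S[(x,y),(x',y')]$ satisfies
\begin{equation}\label{e-swap}
(x',y')=(y\oplus e,\ x\oplus e)\qquad\text{for some } e\in E.
\end{equation}
Thus $S$ is a sum of $|E|$ weighted exchanges of $x$ and $y$. We first use these exchanges to delete edges from the pattern.

\medskip
\noindent{\bf Proof of Theorem \ref{t-all}:}\,
Let $a\ge b\ge c$ be the three integers in the definition of $\beta=\beta(h)$. As $h\ge7$, we have $a\ge3$ and $c\ge2$. Hence $1/a+1/b\ge2/(c+1)>1/c$, which gives
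\begin{equation}\label{e-slack}
\beta>a+b .
\end{equation}
Let $0<\theta\le1$. A product with dimensions $n^{a-\theta},n^b,n^c$ splits into $n^{(b+c)\theta/a}$ products with dimensions $m^a,m^b,m^c$, where $m=n^{1-\theta/a}$. By (\ref{e-slack}),
\begin{equation}\label{e-mono}
\omega(a-\theta,b,c)\le\Bigl(1-\frac\theta a\Bigr)\beta+\frac\theta a(b+c)<\beta .
\end{equation}

Fix two variables $x,y$ and a set $Z$ of $c$ further variables. Let $W$ be the set of the remaining $a+b-2$ variables. Say that $w\in W$ is {\em detached} if the table $g_{yw}$ is identically $1$. We prove, by downward induction on $i$, that there is a $\delta_i>0$ such that every clique sum with at least $i$ detached variables can be evaluated in $O(n^{\beta-\delta_i})$ operations. The case $i=0$ gives the theorem, with $\varepsilon_h=\delta_0/2$.

If $i=|W|$, then $y$ interacts only with $x$ and $Z$. Sum over $y$ for every assignment to $x$ and $Z$. This takes $O(n^{c+2})$ operations, and $c+2\le a+b$. What remains is the trace of a product of three matrices, for groups of sizes $a-1$, $b$ and $c$, where $x$ is in the first group and $Z$ is the third. By (\ref{e-slack}) and (\ref{e-mono}), the exponent is less than $\beta$.

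Now let $i<|W|$. We may assume that exactly $i$ variables are detached. Partition $W=X\cup Y$ with $|X|=a-2\ge1$ and $|Y|=b$, so that $X$ contains a variable that is not detached. Apply Lemma \ref{l-split} with $r=\log n$, and with $\Delta$ so close to $1/2$ that $|E|=O(n^{\delta_{i+1}/2})$. For a fixed assignment to $X\cup Y\cup Z$, put
$$
P(x,y)=g_{xy}\prod_{w\in X}g_{xw}\prod_{w\in Y}g_{xw}\,g_{yw},\qquad
Q(x,y)=\prod_{w\in X}g_{yw}\prod_{w\in Z}g_{xw}\,g_{yw},
$$
and let $g$ be the product of the tables within $X\cup Y\cup Z$. Then
$$
\Gamma=\sum_{X,Y,Z}g\cdot(P^TU)(VQ)\;+\;\sum_{X,Y,Z}g\cdot P^TSQ .
$$

Consider the first sum. The vector $P$ depends only on $(X,Y)$, and $Q$ only on $(X,Z)$. By Lemma \ref{l-split}(d), computing all the vectors $P^TU$ and $VQ$ has exponent $a+b$. Their length is $O(n^{2-\theta}\log n)$, where $\theta=(1-\ent(\Delta))/2>0$. Joining their index to the group $X$ turns the sum into a trace with exponent $\omega(a-\theta,b,c)$. Both exponents are less than $\beta$.

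By (\ref{e-swap}), the second sum is $\sum_{e\in E}\Gamma_e$, where
$$
\Gamma_e=\sum_{X,Y,Z}\ \sum_{x,y}g\cdot P(x,y)\;S[(x,y),(y\oplus e,x\oplus e)]\;Q(y\oplus e,x\oplus e).
$$
Each $\Gamma_e$ is itself a clique sum. Its tables are
\begin{align*}
g^e_{xy}(x,y)&=g_{xy}(x,y)\,S[(x,y),(y\oplus e,x\oplus e)],\\
g^e_{xw}(x,w)&=g_{xw}(x,w)\,g_{yw}(x\oplus e,w), & g^e_{yw}(y,w)&=1 &&(w\in X),\\
g^e_{xw}(x,w)&=g_{yw}(x\oplus e,w), & g^e_{yw}(y,w)&=g_{xw}(y\oplus e,w) &&(w\in Z),
\end{align*}
and all other tables are unchanged. Every variable of $X$ is now detached, and the detached variables of $Y$ remain so. By induction, the second sum takes $O(|E|n^{\beta-\delta_{i+1}})=O(n^{\beta-\delta_{i+1}/2})$ operations. \npf

For large $h$ we apply the lemma to tuples of variables, in all three groups at once. We also handle all the exchanges in a single matrix product.

\medskip
\noindent{\bf Proof of Theorem \ref{t-large}:}\,
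After adding at most $74$ dummy variables, we may assume that $h=75j$. Put $N=n^{25j}$. We show that $O(nN^{2.2433})$ operations suffice. This proves the theorem, since $1+2.2433(h+74)/3<0.74777h+57$.

Divide the variables into three groups of size $25j$, indexed modulo $3$. Divide group $i$ into two tuples $x_i,y_i$ of $2j$ variables each, and a tuple $W_i$ of $21j$ variables. Write $\Gamma=\tr(A_1A_2A_3)$, where $A_i$ is an $N\times N$ matrix whose rows are the assignments to group $i$ and whose columns are the assignments to group $i+1$. An entry of $A_i$ is the product of
\begin{itemize}
\item all the tables between groups $i$ and $i+1$,
\item all the tables inside group $i$, except those between $x_i$ and $W_i$,
\item all the tables between $x_{i+1}$ and $W_{i+1}$.
\end{itemize}
Apply Lemma \ref{l-split} with $2^r=N^{0.08}$ and $\Delta=0.34$. Let $L_i=U_iV_i$ and $S_i$ act as $L=UV$ and $S$ on $(x_i,y_i)$, and as the identity on $W_i$. Multiplying an $N\times N$ matrix by $L_i$, $U_i$ or $V_i$ in the obvious way takes $N^{2.16+o(1)}$ operations. Put $M_i=A_{i-1}S_iA_i$. Inserting $L_i+S_i$ before $A_i$, for $i=1,2,3$ in turn, gives
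\begin{equation}\label{e-three}
\Gamma=\tr(L_1A_1L_2A_2L_3A_3)+\tr(M_1A_2)+\tr(M_2A_3L_1)+\tr(M_3L_1A_1L_2).
\end{equation}

The first term is the trace of the product of $V_1A_1U_2$, $V_2A_2U_3$ and $V_3A_3U_1$. Since $\ent(0.34)<0.9249$, Lemma \ref{l-split}(d) shows that these matrices have order $O(N^{0.84+0.08\cdot1.9625})=O(N^{0.997})$. As $0.997\cdot9/4<2.2433$, this term is within the bound.

Once the $M_i$ are known, the other three terms take $N^{2.16+o(1)}$ operations, because the trace of a product of two matrices takes linear time. So it remains to compute $M_i$. Write $W=W_i$, and let $Z$ and $Y$ denote assignments to groups $i-1$ and $i+1$. We have
$$
M_i[Z,Y]=\sum_{W}\ \sum_{x,y,x',y'}A_{i-1}[Z,(x,y,W)]\ S[(x,y),(x',y')]\ A_i[(x',y',W),Y].
$$
Because of how the tables were distributed, no table in this expression joins $W$ to $y$ or to $x'$. Hence
$$
M_i[Z,Y]=\sum_{(x,y')\text{ biased}}\chi(x,y',Y,Z)\ \psi(x,y',Y,Z).
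$$
Here $\chi$ is the sum over $W$ of the product of the tables that involve $W$, and $\psi$ is the sum over $y$ and $x'$ of the product of all other factors.

Since $\ent(0.16)<0.635$, there are $O(N^{0.08\cdot1.635})=O(N^{0.1308})$ biased pairs. By (\ref{e-swap}), $x'$ is determined by $x,y,y'$. So direct summation gives all values of $\psi$ in $N^{2+0.1308+0.08+o(1)}$ operations, which is within the bound.

To compute $\chi$, split $Y$ into two tuples $Y_1,Y_2$, with $Y_2$ as long as possible subject to having at most $N^{0.0654}$ values. Each table involves only two variables. Therefore $\chi$ is a matrix product with rows $(x,y',Y_1)$, inner index $W$ and columns $(Y_2,Z)$. Its dimensions are $O(nN^{1.0654})$, $N^{0.84}$ and at most $N^{1.0654}$. As
$$
\varphi(1.0654,\,1.0654,\,0.84)<2.24323,
$$
it takes $O(nN^{2.2433})$ operations. \npf

\section{Heaviest $H$-subgraphs of vertex-weighted graphs}

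We combine the counting algorithms with three known techniques, due to Abboud, Lewi and Williams \cite{ALW14}, Frank and Tardos \cite{FT87}, and Czumaj and Lingas \cite{CL09}. We include the arguments in the form needed here.

\begin{lemma}[\cite{ALW14}]\label{l-exact}
Let $w$ assign nonnegative integers of size $n^{O(1)}$ to $n$ vertices, and let $\tau$ be an integer. The set of $h$-tuples with $w(v_1)+\cdots+w(v_h)=\tau$ is a union of $n^{o(1)}$ sets, each defined by conditions on pairs of coordinates. The conditions can be tabulated in $n^{2+o(1)}$ time.
\end{lemma}

\begin{proof}
Write the numbers in base $2^{\lceil\sqrt{\log n}\rceil}$, with $O(\sqrt{\log n})$ digits. There are $n^{o(1)}$ possible sequences of carries. For each one, the equation becomes $\sum_iz_i(v_i)=0$, where $z_i(v_i)$ is the vector of digits of $w(v_i)$, with a fixed vector subtracted when $i=1$. This holds if and only if the $h^2$ inner products $\langle z_i(v_i),z_j(v_j)\rangle$ sum to zero. Each inner product has $n^{o(1)}$ possible values. Take one set for every choice of these values with sum zero.
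\end{proof}

\begin{lemma}[\cite{FT87}]\label{l-ft}
Given $w\in\mathbb{R}^n$, one can compute an integer vector $\bar w$ with $O(n^3)$-bit entries such that $w\cdot b$ and $\bar w\cdot b$ have the same sign for every integer vector $b$ with $\|b\|_1\le2h$. Reals are only added and compared, and the running time is a polynomial in $n$ whose degree does not depend on $h$.
\end{lemma}

\begin{proof}
We store a difference of two reals as a pair, and multiply a real by an integer by repeated doubling. Put $K=2^{n^2}(8h)^n$ and $w^0=w$.

Suppose $w^i\ne0$, and let $\mu=\|w^i\|_\infty$. By binary search, find a rational vector $\alpha\in[-1,1]^n$ with $\|\alpha-w^i/\mu\|_\infty\le1/(8hK)$ that agrees with $w^i/\mu$ wherever the latter is $0$ or $\pm1$. The simultaneous approximation algorithm of \cite{LLL82} finds, in polynomial time, an integer $1\le\ell\le K$ and an integer vector $p^i$ with $\|\ell\alpha-p^i\|_\infty\le1/(8h)$. Put $w^{i+1}=\ell w^i-\mu p^i$.

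Then $\|w^{i+1}\|_\infty\le\mu/(4h)$, so $|w^{i+1}\cdot b|\le\mu/2$. It follows that $w^i\cdot b$ has the sign of $p^i\cdot b$ if this is nonzero, and the sign of $w^{i+1}\cdot b$ otherwise. Also, $w^{i+1}$ vanishes wherever $w^i$ is $0$ or $\pm\mu$, so the process reaches the zero vector within $n$ steps. Since $|p^i\cdot b|\le2hK$, we can take $\bar w=\sum_i(2hK+1)^{n-i}p^i$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t-weight}:}\,
(i) Add a constant to make all weights nonnegative. The conditions in Lemma \ref{l-exact} can be multiplied into the tables. Thus $n^{o(1)}$ clique sums decide whether there is a copy of $H$ of a prescribed weight. Suppose that $G$ contains a copy, and let $\tau_i$ be the maximum weight of a copy under the weights $\lfloor w/2^i\rfloor$. Then $\tau_i=0$ once $2^i$ exceeds all weights, and $2\tau_{i+1}\le\tau_i\le2\tau_{i+1}+h$. So $O(1)$ tests per bit determine $\tau_0$. A further $O(\log n)$ tests, in which we repeatedly halve the range of a variable, produce a copy of weight $\tau_0$. The exponents obtained in Sections 3 and 4 are strictly smaller than the stated ones, so the factor $n^{o(1)}$ is absorbed.

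(ii) Sort the vertices by weight. Cut the range of each of the four variables into $p$ equal intervals, where $p$ is a constant. Use the algorithm of Section 3 to find which of the $p^4$ boxes contain a copy of $H$. The boxes lie on at most $4p^3$ lines in direction $(1,1,1,1)$. On each line, every copy in a later box is at least as heavy as every copy in an earlier one. It therefore suffices to recurse into the last nonempty box of each line. The running time satisfies $T(n)\le4p^3T(\lceil n/p\rceil)+O(n^{3.1245})$. If $p$ is so large that $4p^3<p^{3.1245}$, then $T(n)=O(n^{3.1245})$.

(iii) Replace $w$ by the vector $\bar w$ of Lemma \ref{l-ft}, which orders the copies of $H$ in the same way. Proceed as in (i). There are now $O(n^3)$ tests, on numbers with $O(n^3)$ bits. Perform each test modulo a random prime below $n^{h+10}$. A congruence is equivalent to one of $h$ equations between the residues, and Lemma \ref{l-exact} applies to these. A test errs only if the prime divides one of at most $n^h$ nonzero numbers with $O(n^3)$ bits. This has probability $O(n^{-6})$, so all tests are correct with high probability. \npf

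\section{Concluding remarks and open problems}

We showed that the bound $n^{\beta(h)}$ for finding and counting $H$-subgraphs can be improved by a polynomial factor for $h=4$, $h=5$ and every $h\ge7$. The savings are small, and the algorithms are not practical. The following questions remain.\\
(i) Can $6$-cliques be counted in $O(n^{4.5-\varepsilon})$ time? Section 3 moves a vertex between two groups whose sizes differ by one, and Section 4 needs a group with at least three vertices. The partition $6=2+2+2$ allows neither.\\
(ii) Can $4$-cliques be detected in $n^{3+o(1)}$ time?\\
(iii) What is the infimum of the constants $c$ such that $h$-cliques can be counted in $O(n^{ch})$ time for all large $h$? Theorem \ref{t-large} gives $c<0.7478$. Is it less than $2/3$?\\
(iv) Can a heaviest $K_5$ be found in $O(n^{4-\varepsilon})$ time under real vertex weights? The recursion in Theorem \ref{t-weight}(ii) requires an exponent greater than $h-1$.

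\end{document}
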